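\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\gothm}{\mathfrak{m}}
\newcommand{\gotho}{\mathfrak{o}}
\newcommand{\gothp}{\mathfrak{p}}
\newcommand{\gothP}{\mathfrak{P}}
\newcommand{\gothS}{\mathfrak{S}}
\newcommand{\alg}{\mathrm{alg}}
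\newcommand{\gp}{\mathrm{gp}}
\newcommand{\sat}{\mathrm{sat}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\RZ}{RZ}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Semistable reduction for overconvergent $F$-isocrystals\\ without alterations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an overconvergent $F$-isocrystal on a variety $X$ over a perfect field extends, with logarithmic poles and nilpotent residues, to a (possibly singular) Deligne--Mumford compactification of $X$ itself. Neither a cover nor a modification of $X$ is needed. When $X$ is affine, a finite \'etale cover of $X$ replaces the stack by a scheme. Both results allow singular $X$ and arbitrary partial compactifications. The proofs combine Kedlaya's semistable reduction theorem with a descent argument on relative Riemann--Zariski spaces.
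\end{abstract}

\tableofcontents

\section{Introduction}

Let $\calE$ be an overconvergent $F$-isocrystal on a variety $X$ of characteristic $p>0$. The semistable reduction theorem, conjectured by Shiho \cite[Conjecture~3.1.8]{shiho2} and proved by Kedlaya \cite{part1, part2, part3, part4}, provides a logarithmic extension of the pullback of $\calE$ along an alteration. The alteration is assembled in \cite{part2} from pieces indexed by valuations, and there is no control on what it does over $X$. It may be ramified, or have fibres of positive dimension, at points where $\calE$ has no singularity at all.

In this paper we show that a logarithmic extension can be obtained by changing only the boundary, provided that the boundary is allowed singularities and finite stabilizers. The rest of this introduction states the results, compares them with earlier work, and describes the layout of the paper.

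\subsection{Removing the alteration}

Let $k$ be a perfect field of characteristic $p$, and let $X \hookrightarrow \overline{X}$ be a dense open immersion of $k$-varieties. We do not assume that $X$ is smooth or that $\overline{X}$ is proper. Let $\calE$ be an $F$-isocrystal on $X$ overconvergent along $\overline{X} \setminus X$. By a \emph{log-extension} of $\calE$, we mean a locally free convergent log-$F$-isocrystal with nilpotent residues which restricts on $X$ to the convergent $F$-isocrystal underlying $\calE$. On a smooth pair this is the usual notion (Theorem~\ref{T:input}).

\begin{theorem} \label{T:main}
There exist a Deligne--Mumford stack $\calX$ with a fine log structure, whose coarse space $T$ is a variety, and a proper morphism $\calX \to \overline{X}$, with the following properties.
\begin{enumerate}
\item[(a)] The morphism $\calX \to \overline{X}$ is an isomorphism over $X$. The open subset $X$ is dense in $\calX$, and the log structure is trivial on it.
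\item[(b)] $\calE$ has a log-extension to $\calX$. The stabilizer of each geometric point acts faithfully on the fibre of this extension.
\item[(c)] Let $(Y,D)$ be a smooth pair, and let $g: Y \to T$ be a morphism with $g(Y \setminus D) \subseteq X$. Then $g^* \calE$ has a log-extension to $(Y,D)$ if and only if $g$ lifts to $\calX$.
\end{enumerate}
\end{theorem}

Part (c) says that $\calX$ classifies the solutions of the semistable reduction problem lying over $T$. One recovers Kedlaya's theorem, which is an input to the proof, by covering $\calX$ with a smooth pair. We also show that $\calX$ can be taken to be a scheme exactly when the local monodromy representations of $\calE$ at all valuations are trivial (Theorem~\ref{T:extend}). For affine $X$, this can be arranged by a cover which is \'etale over all of $X$.

\begin{theorem} \label{T:affine}
Suppose that $X$ is affine. There exist a finite group $G$, an \'etale $G$-torsor $X' \to X$, and a fine log scheme $T'$ with $G$-action, proper over $\overline{X}$, with the following properties.
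\begin{enumerate}
\item[(a)] The inverse image of $X$ in $T'$ is $X'$. It is dense, and the log structure is trivial on it.
\item[(b)] The pullback of $\calE$ has a $G$-equivariant log-extension to $T'$.
\item[(c)] For every smooth pair $(Y,D)$ over $\overline{X}$ such that $Y \setminus D \to \overline{X}$ factors through $X'$, the pullback of $\calE$ has a log-extension to $(Y,D)$.
\end{enumerate}
\end{theorem}

For smooth $X$, one would like $\calX$ and $T'$ to be smooth with normal crossings boundary. Even for constant $\calE$ this is a problem of resolution of singularities, and we obtain it only in low dimension (Corollary~\ref{C:smooth}). We do not prove Theorem~\ref{T:affine} for nonaffine $X$.

\subsection{Relation to earlier work}

The question of controlling the alteration over $X$ was raised by Kedlaya \cite[Appendix]{part3}, \cite[Remark~7.9]{notes}. For $k$ finite, $X$ smooth and $\overline{X}$ proper, Abe and Esnault \cite[Remark~4.4]{abe-esnault} used $\ell$-adic companions to find a finite \'etale cover with unipotent local monodromy. Their argument does not apply to partial compactifications, and the extension itself still lives on an alteration of the cover. Langer and Zhang \cite{langer-zhang} replace proper covers by finite \'etale ones for isocrystals which become trivial. The more recent treatments of semistable reduction in \cite{families} and \cite{liu} retain the alteration.

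Our method is to descend the extension supplied by Kedlaya. The descent datum is given over $X$, and it need not extend over the boundary of any particular compactification. We show that in the limit over all logarithmic compactifications of $X$, local monodromy is the only obstruction. We then return to a finite level by compactness, as in \cite[\S 3.3]{part2}, but with Temkin's relative Riemann--Zariski space \cite{temkin} in place of the space of valuations of the function field.

Several steps adapt known arguments. Proposition~\ref{P:integral} is a logarithmic form of Ogus's proper descent \cite[Theorem~4.6]{ogus}, and we reach its hypotheses through a theorem of F.~Kato \cite{fkato}. The stack is glued from quotient charts as in Vistoli \cite[Proposition~2.8]{vistoli}. The covers in Theorem~\ref{T:affine} use Abhyankar's observation that adding $p$-th powers to an equation does not disturb \'etaleness.

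\subsection{Structure of the paper}

In Section~\ref{sec:val}, we recall relative Riemann--Zariski spaces and add log structures to them.

In Section~\ref{sec:descent}, we prove two descent results for convergent log-isocrystals.

In Section~\ref{sec:extend}, we define local monodromy at a valuation, and construct log-extensions when it is trivial.

In Section~\ref{sec:kill}, we eliminate local monodromy, first by a stack and then by a finite \'etale cover. This proves the two theorems.

\section{Models and valuations} \label{sec:val}

\setcounter{theorem}{0}
\begin{convention}
Throughout, $k$ is a perfect field of characteristic $p$, and $K$ is a complete discretely valued field of characteristic $0$ with residue field $k$. We fix a power $q$ of $p$ and a lift to $K$ of the $q$-power Frobenius. Varieties are reduced, separated and of finite type over $k$. A \emph{smooth pair} $(Y,D)$ is a smooth, possibly disconnected variety with a strict normal crossings divisor, viewed as a log scheme. Log structures on schemes of finite type are fine, with charts Zariski locally, and fibre products are taken among fine log schemes. We write $\overline{M} = M/\calO^*$.
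\end{convention}

We use the following fact under the name \emph{compactness}. Let $(S_\alpha)$ be a cofiltered system of noetherian schemes, and let $B_\alpha \subseteq S_\alpha$ be constructible subsets which the transition maps carry into one another. If $\varprojlim B_\alpha$ is empty, then some $B_\alpha$ is empty. Indeed, each $B_\alpha$ is compact and Hausdorff for the patch topology.

\subsection{Relative Riemann--Zariski spaces}

\begin{defn}
A \emph{pair} $(X,T)$ is a variety $T$ with a dense open subset $X$ whose complement is the support of an effective Cartier divisor. We write $t$ for a local equation of this divisor. For a $T$-scheme $S$, put $S^\circ = S \times_T X$.

A \emph{model} of $(X,T)$ is a variety $T'$, proper over $T$, in which $(T')^\circ = X$ is dense. Blowups with centre outside $X$ are cofinal among models \cite[5.7.12]{rg}. Put $\RZ(X,T) = \varprojlim T'$. This locally ringed space is compact for the patch topology, and it surjects onto each model.
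\end{defn}

\begin{defn}
A \emph{valuation} $v = (x,V)$ of $(X,T)$ consists of a point $x \in X$ and a valuation ring $V$ of $k(x)$ such that $x$ extends to $\Spec V \to T$. It is \emph{unbounded} if only the generic point of $\Spec V$ maps into $X$. We write $I_v$ for the inertia group of a chosen extension of $V$ to $k(x)^{\alg}$.
\end{defn}

\begin{prop}[Temkin] \label{P:temkin}
Taking centres identifies the unbounded valuations with the points of $\RZ(X,T)$. The local ring at $v = (x,V)$ is the inverse image $A_v$ of $V$ in $\calO_{X,x}$.
\end{prop}
\begin{proof}
See \cite[Proposition~2.2.1, Corollary~3.4.7]{temkin}.
\end{proof}

In particular, $A_v[1/t] = \calO_{X,x}$. A generization of $v$ either is a localization of $V$ or is a point of $X$, that is, a trivial valuation. If $(S^\circ,S)$ is a pair over $T$, then the map $\RZ(S^\circ,S) \to \RZ(X,T)$ is restriction of valuations.

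\begin{lemma} \label{L:cofinal}
Let $U$ be a variety \'etale over $T$, and let $P^\circ \to U^\circ$ be finite \'etale. For a model $T'$, let $P_{T'}$ be the integral closure of $U \times_T T'$ in $P^\circ$. Then the $P_{T'}$ are cofinal among the models of $(P^\circ,P_T)$.
\end{lemma}
\begin{proof}
We must show that a coherent ideal on $P_T$ containing a power of $t$ becomes invertible on some $P_{T'}$. By compactness, it suffices to check this in the limit, over each $v = (x,V)$.

We may take $U$ and $T$ affine. Put $J = \gothm_{X,x} \subset A_v$, $A' = \calO(U) \otimes A_v$ and $C = \calO(P^\circ) \otimes A_v$. Let $B$ be the integral closure of $A'$ in $C$. Since $J = tJ$, an element of $JC$ has characteristic polynomial with lower coefficients in $JA'$. Hence $JC \subseteq B$, and $B/JC$ is the integral closure of the \'etale $V$-algebra $A'/JA'$ in the finite product of fields $C/JC$. The local rings of $B/JC$ are therefore valuation rings. Since $JC \subseteq t^n B$ for all $n$, Nakayama's lemma shows that a finitely generated ideal of $B$ containing a power of $t$ is locally principal.
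\end{proof}

\subsection{Log models}

\begin{defn}
A \emph{log model} of $(X,T)$ is a model with a fine log structure $M$, trivial on $X$, such that $\overline{M}^{\gp}$ is generated by global sections. (By Hilbert's Theorem~90, this last condition implies that charts exist Zariski locally.)
\end{defn}

Any finite family of effective Cartier divisors supported outside $X$ defines a log model. One obtains further log models by taking the closure of $X$ in a fibre product, a saturation, or a log blowup along finitely many global sections of $\overline{M}^{\gp}$. In particular, log models form a cofiltered category. If $(Y,D)$ is a smooth pair, then a morphism from $Y$ to a log model which carries $Y \setminus D$ into $X$ underlies a unique morphism of log schemes.

\begin{lemma} \label{L:monoid}
For $v = (x,V) \in \RZ(X,T)$, the direct limit over all log models of the stalks of $M$ at the centres of $v$ is $A_v \cap \calO_{X,x}^*$.
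\end{lemma}
\begin{proof}
An element $b$ of $A_v \cap \calO_{X,x}^*$ divides a power of $t$. So near the centre of $v$ on some model, it defines a divisor supported outside $X$. Blow up the closure of this divisor and add the resulting Cartier divisor to the log structure. This proves surjectivity.

Suppose that two germs $a,a'$ have the same image. After a log blowup, one of them divides the other, say $a = ca'$. Then $c$ has image $1$, so $c=1$.
\end{proof}

\subsection{Leading terms}

Let $\kappa$ be an algebraically closed extension of $k$, and let $\Lambda$ be a divisible totally ordered group. The Hahn series field $\Omega = \kappa((\tau^\Lambda))$ is algebraically closed and maximally complete. Let $\lt: \Omega^* \to \kappa^* \times \Lambda$ record the leading coefficient and exponent.

\begin{defn}
A \emph{leading term map} on a valued field $F$ is a homomorphism $\lambda: F^* \to \kappa^* \times \Lambda$ which is given on units by an embedding of the residue field into $\kappa$, and which induces an ordered embedding of the value group into $\Lambda$.
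\end{defn}

The next lemma is a standard embedding argument in the theory of valued fields.

\begin{lemma} \label{L:embed}
Let $F \subseteq F_1$ be valued fields, and let $\lambda$ be a leading term map on $F_1$. Any embedding $\iota: F \to \Omega$ with $\lt \circ \iota = \lambda|_F$ extends to an embedding of $F_1$ with $\lt \circ \iota = \lambda$.
\end{lemma}
\begin{proof}
Extend the valuation and the residue embedding to $F_1^{\alg}$. Then extend $\lambda$, using the divisibility of $\kappa^* \times \Lambda$. We may thus assume that $F_1$ is algebraically closed.

Choose $a_i \in F_1^*$ whose values form a rational basis modulo the values of $F$, and units $b_j$ whose residues form a transcendence basis over the residue field of $F$. Send these elements to elements of $\Omega$ with the prescribed leading terms. In both fields, the leading term of a polynomial in the $a_i,b_j$ is computed from its monomials of least value, without cancellation. So $\iota$ extends as required to $F_2 = F(a_i,b_j)$.

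Next choose any valued embedding of $F_2^{\alg}$ extending $\iota$. After composing with an element of the decomposition group, it induces the right residue embedding. It then differs from $\lambda$ by a character of the quotient of the two value groups. Every such character comes from the inertia group, so we can correct this as well.

Finally, $F_1$ is an immediate extension of $F_2^{\alg}$. The embedding extends to $F_1$ because pseudo-Cauchy sequences have pseudo-limits in $\Omega$ \cite{kaplansky}, and the leading terms then agree automatically.
\end{proof}

\section{Descent for log-isocrystals} \label{sec:descent}

From now on, a \emph{log-$F$-isocrystal} is a locally free convergent log-isocrystal in the sense of \cite{shiho1, shiho2}, with nilpotent residues and a Frobenius structure. On a Deligne--Mumford stack, such objects are defined by \'etale descent. We need the following two results of Kedlaya.

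\setcounter{theorem}{0}
\begin{theorem} \label{T:input}
\begin{enumerate}
\item[(a)] Let $(X,T)$ be a pair, and let $\calE$ be an $F$-isocrystal on $X$ overconvergent along $T \setminus X$. There is a proper surjection $Y \to T$ such that $(Y, Y \setminus Y^\circ)$ is a smooth pair, on which the pullback of $\calE$ has a log-extension.
\item[(b)] For a smooth pair $(Y,D)$, the restriction functors from log-$F$-isocrystals on $(Y,D)$ to $F$-isocrystals overconvergent along $D$, and from these to convergent $F$-isocrystals on $Y \setminus D$, are fully faithful.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), apply \cite[Theorem~4.1]{dejong} to each component of $T$, and then \cite[Theorem~2.4.4]{part4}. For (b), see \cite[Theorem~6.4.5]{part1} and \cite[Theorem~4.2.1]{part2}.
\end{proof}

\subsection{Values at points}

Locally, a log scheme $S$ has a strict closed immersion into the $p$-adic completion $\gothP$ of $\Spec \gotho_K[Q][z_1,\dots,z_m]$, where $Q$ is a fine monoid with $Q^{\gp}$ free. We call $\gothP$ a \emph{frame}. A log-$F$-isocrystal $\calH$ is realized by a vector bundle with logarithmic connection on the tube $]S[_{\gothP}$. A \emph{section} of $\calH$ means a morphism of isocrystals $\calO \to \calH$, or equivalently a horizontal section on the tube \cite[\S 2.2]{shiho2}.

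\begin{defn}
For a perfect $k$-algebra $B$, put $\WW(B) = W(B) \otimes_{W(k)} K$. Let $s$ be a morphism of schemes from $\Spec B$ to a framed open subset of $S$. The \emph{value} $\calH(s)$ is the evaluation of $\calH$ on $W(B) \otimes_{W(k)} \gotho_K$, with the log structure induced by $m \mapsto [s^* m]$. Concretely, it is the pullback along the map to $\gothP$ given by the Teichm\"uller lifts of $Q$ and of the $z_i$. The Taylor isomorphism identifies the results for different frames.

Thus $\calH(s)$ is a finite projective $\WW(B)$-module. Its formation commutes with change of $B$ and with pullback along morphisms of log schemes. For a geometric point $s$, it is the \emph{fibre} of $\calH$. A section $h$ has a value $h(s) \in \calH(s)$.
\end{defn}

Taking for $B$ the perfection of the ring of an affine open subset, and looking at Witt components, we see that the locus where $h(s) \neq 0$ is open. The same holds for the locus where two sections have different values, whenever the corresponding $\WW(B)$-modules are identified.

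We say that $\calH$ is \emph{of smooth origin} if it is the pullback of a log-$F$-isocrystal on a smooth pair.

\begin{lemma} \label{L:residue}
Let $\calH$ be of smooth origin, and let $s$ be a closed point of $S$. Evaluation identifies the horizontal sections of $\calH$ on the residue class $]s[$ with the common kernel of the residues on $\calH(s)$. In particular, a section of $\calH$ is determined by its values at geometric points.
\end{lemma}
\begin{proof}
We may assume that $s$ is rational. On a residue polydisc of a smooth pair, a log-$F$-isocrystal has a basis in which the connection is $d + \sum N_i \, d\log t_i$, with commuting nilpotent constant matrices $N_i$ \cite[\S\S 3.3, 3.6]{part1}. Pull this basis back to $]s[$.

Choose monomials $m_j$ forming a basis of $\overline{M}_s^{\gp} \otimes \QQ$. Each $d\log t_i$ is a rational combination of the $d\log m_j$ and of $d \log u_i$, for a unit $u_i$ congruent to $1$. The functions $\log u_i$ converge on $]s[$. After a unipotent change of basis, the connection is therefore $d + \sum N'_j \, d\log m_j$, where the $N'_j$ span the residues at $s$.

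The space $]s[$ is reduced. It is connected, because $\gothP$ has reduced special fibre \cite{bosch}. No nonzero constant combination of the $d\log m_j$ is exact, as one sees by taking residues at the Teichm\"uller point. Put the $N'_j$ in triangular form. By induction on the coordinates, a horizontal section is constant and is killed by each $N'_j$. The converse is clear.
\end{proof}

\subsection{Integral morphisms}

Recall that base change of an integral morphism of fine log schemes is computed on underlying schemes, and that an integral log smooth morphism is flat \cite[\S 4]{kkato}.

\begin{prop} \label{P:integral}
Let $S' \to S$ be integral, proper and surjective. Then log-$F$-isocrystals, their morphisms, and their sections satisfy effective descent along $S' \to S$.
\end{prop}
\begin{proof}
Let $\gothS$ be an affine enlargement of $S$, with reduced special fibre $\gothS_0 \to S$. Cover $S' \times_S \gothS_0$ by finitely many \'etale open sets $S'_i$, each with an exact closed immersion into a formal scheme $\gothP_i$ which is log smooth over $\gothS$. After shrinking $\gothP_i$ around $S'_i$, it is integral over $\gothS$, hence flat.

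We claim that the tubes $]S'_i[$ cover the adic space $\gothS_K$. Take a point $\Spa(C,C^+) \to \gothS_K$ with $C$ complete and algebraically closed. Let $\widetilde{C}$ be the residue field of $\gotho_C$, and let $\widetilde{C}^+$ be the image of $C^+$ in it. By properness and surjectivity, $\Spec \widetilde{C}^+ \to \gothS_0$ lifts to some $S'_i$. By flatness, the resulting $\widetilde{C}$-point of $\gothP_i$ lifts to an $\gotho_C$-point over the given point of $\gothS$. This lift is a $C^+$-point, and it lies in the tube. The claim follows.

Flat morphisms of quasicompact rigid spaces have open image \cite[Corollary~5.11]{bl}. Hence finitely many closed tubes already cover $\gothS_K$. Their disjoint union is the generic fibre of an enlargement $\gothS'$ of $S'$, with $\gothS'_K \to \gothS_K$ faithfully flat. By integrality, the fibre powers of $\gothS'_K$ over $\gothS_K$ come from enlargements of the fibre powers of $S'$ over $S$.

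A descent datum along $S' \to S$ thus gives one along $\gothS'_K \to \gothS_K$. By faithfully flat descent in rigid geometry \cite[Theorem~3.1]{bg}, we obtain a vector bundle on $\gothS_K$. Two choices of $\gothS'$ are compared through their product, so this bundle is functorial in $\gothS$. Sections, morphisms and Frobenius structures descend in the same way. Nilpotence of residues descends because an integral morphism is injective on the stalks of $\overline{M}^{\gp}$.
\end{proof}

\subsection{Coverings}

By a \emph{log modification}, we mean the saturation of a log blowup. We use the following theorem of F.~Kato \cite{fkato}, applied to the saturations of the source and the target.

\begin{theorem} \label{T:kato}
Let $S' \to S$ be a morphism of log schemes of finite type. \'Etale locally on $S$, there is a log modification $S_1 \to S$ such that $(S' \times_S S_1)^{\sat} \to S_1$ is integral.
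\end{theorem}

\begin{defn}
A proper morphism $S' \to S$ is a \emph{covering} if, \'etale locally on $S$, there exist a log modification $S_1 \to S$, an integral proper surjection $S'_1 \to S_1$, and an $S$-morphism $S'_1 \to S'$.
\end{defn}

\begin{prop} \label{P:covering}
Let $f: S' \to S$ be a covering, let $\calH$ be of smooth origin on $S$, and let $h$ be a section of $f^* \calH$. Suppose that the value of $h$ at a geometric point of $S'$ depends only on its image in $S$. Then $h$ is the pullback of a unique section of $\calH$.
\end{prop}
\begin{proof}
Uniqueness follows from Lemma~\ref{L:residue}, so we may work locally. By the same lemma, the two pullbacks of $h$ to $S'_1 \times_{S_1} S'_1$ agree. By Proposition~\ref{P:integral}, we are reduced to the case $S' = S_1$. Choose a frame $\gothP$ such that $S_1$ is induced by a proper birational toric morphism $\gothP_1 \to \gothP$. The map of tubes $\pi: {]S_1[} \to {]S[}$ is proper, and $\calO \to \pi_* \calO$ is injective. It suffices to show that $h$ vanishes in the coherent sheaf $\calH \otimes (\pi_* \calO/\calO)$. This can be checked on each residue class $]s[$, after a finite extension of $k$.

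Let $e \in \calH(s)$ be the common value of $h$ above $s$. Choose a total order on $\overline{M}_s^{\gp} \otimes \QQ$ for which the nonzero elements of $\overline{M}_s$ are positive. It determines a point $s_1$ over $s$ at which $\overline{M}_s^{\gp} \otimes \QQ \to \overline{M}_{s_1}^{\gp} \otimes \QQ$ is injective. Applying Lemma~\ref{L:residue} at $s_1$, we see that all residues at $s$ kill $e$. Hence $e$ is the value of a horizontal section on $]s[$. The pullback of this section has the same value as $h$ at every point over $s$. So it equals $h$ on $\pi^{-1}(]s[)$, again by Lemma~\ref{L:residue}.
\end{proof}

\section{Local monodromy and log-extensions} \label{sec:extend}

\setcounter{theorem}{0}
\begin{convention} \label{C:setup}
In this section, fix a pair $(X,T)$ and an $F$-isocrystal $\calE$ on $X$ overconvergent along $T \setminus X$. Choose $Y \to T$ as in Theorem~\ref{T:input}(a), and let $\calF$ be the log-extension on $Y$. By de Jong's theorem, choose a proper morphism $(p_1,p_2): Z \to Y \times_T Y$ such that $(Z, Z \setminus Z^\circ)$ is a smooth pair and $Z^\circ \to Y^\circ \times_X Y^\circ$ is surjective. By Theorem~\ref{T:input}(b), the canonical isomorphism on $Z^\circ$ extends to
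\[
h: p_1^* \calF \cong p_2^* \calF.
\]
We view $h$ as a section of the pullback of $\calH = \mathcal{H}om(p_1^* \calF, p_2^* \calF)$ from the smooth pair $Y \times Y$.
\end{convention}

\subsection{Local monodromy}

Let $\Omega$ be an algebraically closed valued field, with valuation ring $\Omega^+$ and residue field $\kappa$. Let $x \in X(\Omega)$ be a point which extends to $\Spec \Omega^+ \to T$. Suppose given a log model $S$ of some pair mapping to $(X,T)$, a log-extension $\calG$ of the pullback of $\calE$ to $S$, and a lift of $x$ which extends to $s: \Spec \Omega^+ \to S$. For instance, we may take $S = Y$. Then $\calG(s)$ is a $\WW(\Omega^+)$-submodule of $\calE(x)$.

This submodule does not depend on $(S,\calG,s)$. Indeed, given two choices, take the closure of the image of $\Spec \Omega$ in the product, alter it to a smooth pair, and apply Theorem~\ref{T:input}(b).

\begin{defn}
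Denote this submodule by $\calE^+(x)$, and put $\overline{\calE}(x) = \calE^+(x) \otimes_{\WW(\Omega^+)} \WW(\kappa)$. Both are functorial in $\Omega$ and commute with its extensions. For a valuation $v$ of $(X,T)$, take for $\Omega$ the algebraic closure of its field. Since $I_v$ acts trivially on $\kappa$, we obtain a linear representation
\[
\rho_v: I_v \to \GL(\overline{\calE}(x)),
\]
the \emph{local monodromy representation} of $\calE$ at $v$. It is compatible with pullback.
\end{defn}

This plays the role of the semisimplified local monodromy representation of \cite[\S 2]{part4}; we use only the definition just given.

\begin{lemma} \label{L:rho}
\begin{enumerate}
\item[(a)] If the lift $s$ above is defined over a subfield $L$ of $\Omega$, then the inertia group of $L$ acts trivially on $\overline{\calE}(x)$. In particular, $\rho_v$ has open kernel.
\item[(b)] If $\rho_v$ is trivial for some $v \in \RZ(X,T)$, then so is $\rho_{v'}$ for every generization $v'$ of $v$.
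\end{enumerate}
\end{lemma}
\begin{proof}
In (a), $\calE^+(x)$ is obtained by base change from the valuation ring of the perfect closure of $L$. This gives the first claim. For the second, lift to $Y$ over a finite extension.

In (b), we may assume that $v'$ is given by the localization of $\Omega^+$ at a prime $\gothp$. Then $I_{v'} \subseteq I_v$ acts linearly, through a finite quotient, on the projective module $\calE^+(x) \otimes \WW(\Omega^+/\gothp)$. The invariants form a direct summand, which has constant rank because $\WW(\Omega^+/\gothp)$ is a domain. The fibres of this module at the generic and closed points of $\Spec \Omega^+/\gothp$ are $\rho_{v'}$ and $\rho_v|_{I_{v'}}$.
\end{proof}

\begin{remark} \label{R:fixed}
Suppose that a finite group $G$ acts on a log scheme $S$ and on a log-$F$-isocrystal $\calG$, and take $g \in G$. By the argument for (b), the geometric points fixed by $g$ at which $g$ acts trivially on the fibre form an open and closed subset of the fixed scheme. Suppose moreover that $S^\circ \to X$ is a $G$-torsor and that $\calG$ is an equivariant log-extension of the pullback of $\calE$. Then, by construction, $\rho_v$ is the action of the image of $I_v$ in $G$ on the fibre of $\calG$ at the centre of a lift of $v$.
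\end{remark}

\subsection{Fibre products in the limit}

Let $\alpha$ run over the diagrams $Z_\alpha \rightrightarrows Y_\alpha \to T_\alpha$ of log models, with equal composites, which lie over $Z \rightrightarrows Y \to T$. Here $Z$ and $Y$ carry the log structures of smooth pairs. These diagrams form a cofiltered system, in which each of the three terms is cofinal among the corresponding log models. Put
\[
R_\alpha = Y_\alpha \times_{T_\alpha} Y_\alpha.
\]
In general $R_\alpha$ has components inside the boundary, so $Z_\alpha \to R_\alpha$ is not surjective. The next result says that this defect disappears in the limit. It does not involve $\calE$.

\begin{prop} \label{P:surjective}
\begin{enumerate}
\item[(a)] Every geometric point of $\varprojlim R_\alpha$ lifts to $\varprojlim Z_\alpha$.
\item[(b)] For each $\alpha$, there is a $\beta$ above $\alpha$ such that $Z_\alpha \times_{R_\alpha} R_\beta \to R_\beta$ is a covering.
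\end{enumerate}
\end{prop}
\begin{proof}
By a \emph{log point}, we mean $\Spec \kappa$ with the log structure $\kappa^* \times \Lambda_{\geq 0}$, for $\kappa$ algebraically closed and $\Lambda$ a divisible totally ordered group. A geometric point of a cofiltered limit of fine log schemes always underlies a log point. To see this, let $N$ be the direct limit of the induced log structures on $\Spec \kappa$. Split $N^{\gp}$ as $\kappa^* \times \overline{N}^{\gp}$, and order $\Lambda = \overline{N}^{\gp} \otimes \QQ$ so that the nonzero elements of the sharp monoid $\overline{N}$ are positive.

We claim that every log point of $\varprojlim R_\alpha$ lifts to a log point of $\varprojlim Z_\alpha$. This implies (a). The two projections of the log point give unbounded valuations $(y_1,V_1)$ and $(y_2,V_2)$ of $(Y^\circ,Y)$ over the same $(x,V)$. By Lemma~\ref{L:monoid}, the maps on log structures give homomorphisms $\calO_{Y,y_i}^* \to \kappa^* \times \Lambda$. These kill $1 + \gothm_{Y,y_i}$, so they define leading term maps on the fields $k(y_i)$. The two maps agree on $k(x)$, again by Lemma~\ref{L:monoid}.

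By Lemma~\ref{L:embed}, we can embed first $k(x)$, and then both $k(y_i)$ over $k(x)$, into $\Omega = \kappa((\tau^\Lambda))$ with these leading terms. We obtain an $\Omega$-point of $Y^\circ \times_X Y^\circ$, which we lift to $Z^\circ$. By properness, it extends to morphisms $\Spec \Omega^+ \to Z_\alpha$. They are morphisms of log schemes for the log structure $\Omega^+ \setminus \{0\}$. Restricting to the closed point gives a log point of $\varprojlim Z_\alpha$ with the prescribed projections. This proves the claim.

For (b), apply Theorem~\ref{T:kato} to $Z_\alpha \to R_\alpha$ on finitely many \'etale open sets. Let $R'$ be one of the resulting log modifications, and let $B \subseteq R'$ be the open complement of the image of $(Z_\alpha \times_{R_\alpha} R')^{\sat}$. The inverse images of $B$ in the schemes $R'_\beta = (R_\beta \times_{R_\alpha} R')^{\sat}$ have empty limit. Indeed, a point of the limit underlies a log point, which lifts to $Z_\alpha$ by the claim and so cannot lie over $B$. By compactness, $R'_\beta$ misses $B$ for some $\beta$. The base change to $R'_\beta$ of our integral proper morphism is then surjective, as required.
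\end{proof}

\begin{prop} \label{P:single}
Suppose that $\rho_v$ is trivial for some $v \in \RZ(X,T)$.
\begin{enumerate}
\item[(a)] Fix a geometric point $\overline{v}: \Spec \kappa \to \RZ(X,T)$ at $v$. There are isomorphisms $\theta_\eta$ from the fibres $\calF(\eta)$ to a fixed vector space, indexed by the $\kappa$-points $\eta$ of $\varprojlim Y_\alpha$ over $\overline{v}$, such that
\[
h(\zeta) = \theta_{p_2(\zeta)}^{-1} \circ \theta_{p_1(\zeta)}
\]
for every $\kappa$-point $\zeta$ of $\varprojlim Z_\alpha$ over $\overline{v}$.
\item[(b)] There exist $\alpha$ and an open neighborhood $U$ of the centre of $v$ in $T_\alpha$ such that, over $U$, the value of $h$ at a geometric point of $Z_\alpha$ depends only on its image in $R_\alpha$.
\item[(c)] The representation $\rho_w$ is trivial for all $w \in \RZ(X,T)$ centred on $U$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Write $v = (x,V)$. Choose an algebraic closure $\Omega$ of the valued field $k(x)$, and an embedding of its residue field into $\kappa$ extending $\overline{v}$. Two such choices are isomorphic, and the automorphism group of each is $I_v$. Since $\rho_v$ is trivial, the space $E = \overline{\calE}(x) \otimes \WW(\kappa)$ is well-defined up to a canonical isomorphism.

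Given $\eta$, make a similar choice $\Omega_1$ for its valued field. The algebraic closure of $k(x)$ in $\Omega_1$ is a choice of $\Omega$. Since $\calE^+$ commutes with extension of fields, we get an isomorphism $\theta_\eta: \calF(\eta) \cong E$. It does not depend on $\Omega_1$, since any two choices are isomorphic. Now compute $\theta_{p_1(\zeta)}$ and $\theta_{p_2(\zeta)}$ inside an algebraic closure of the field of $\zeta$. There $h$ induces the identity of $\calE^+(x)$, which gives the formula.

(b) In the fibre product of the underlying schemes $Z_\alpha \times_{R_\alpha} Z_\alpha$, the pairs of points at which $h$ has different values form an open set. Restrict it over $U$, and pass to the limit over $(\alpha,U)$. A point of the limit lies over a generization of $v$. By Lemma~\ref{L:rho}(b) and part (a), there is no such point. Compactness gives the claim.

(c) Lift $w$ to a point $y$ of $Y^\circ$ over an algebraic closure of its field. For $\gamma \in I_w$, choose a point $z_\gamma$ of $Z^\circ$ over $(y,\gamma y)$, and let $\overline{z}_\gamma$ be its geometric centre on $Z_\alpha$. By definition, $\rho_w(\gamma) = h(\overline{z}_\gamma)^{-1}$. The points $y$ and $\gamma y$ have the same geometric centre on $Y_\alpha$. So by (b), $\rho_w(\gamma)$ does not depend on $\gamma$.
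\end{proof}

\subsection{The extension theorem}

\begin{theorem} \label{T:extend}
\begin{enumerate}
\item[(a)] $\calE$ has a log-extension to some log model of $(X,T)$ if and only if $\rho_v$ is trivial for all $v \in \RZ(X,T)$.
\item[(b)] Consider the direct limit, over all log models, of the categories of log-$F$-isocrystals. The restriction functor from this limit to convergent $F$-isocrystals on $X$ is fully faithful.
\end{enumerate}
\end{theorem}
\begin{proof}
We first observe that descent along $Y_\beta \to T_\beta$ becomes effective on a further log model. Apply Theorem~\ref{T:kato} to this morphism. We may assume that each of the finitely many ideals involved is generated by global sections of $\overline{M}^{\gp}$. Blow up all of these families of sections, saturate, and take the closure of $X$. This gives a log model $T'$ over $T_\beta$. \'Etale locally on $T'$, there is an integral proper morphism $Y' \to T'$ with a $T_\beta$-morphism $Y' \to Y_\beta$. It is surjective, because it is so over the dense subset $X$. By Proposition~\ref{P:integral}, an object or morphism on $Y_\beta$ with a descent datum relative to $T_\beta$ descends locally on $T'$. The local results glue, since the product of two choices of $Y'$ is another one.

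(a) Necessity is Lemma~\ref{L:rho}(a). Conversely, suppose that every $\rho_v$ is trivial. By Proposition~\ref{P:single}(b) and the quasicompactness of $\RZ(X,T)$, there is an $\alpha$ such that the value of $h$ at any geometric point of $Z_\alpha$ depends only on its image in $R_\alpha$. By Propositions~\ref{P:surjective}(b) and~\ref{P:covering}, $h$ descends to a morphism $p_1^* \calF \to p_2^* \calF$ on some $R_\beta$, and so does its inverse. By Lemma~\ref{L:residue}, this isomorphism commutes with Frobenius and is the canonical one over $X$.

The locus in $Y_\beta \times_{T_\beta} Y_\beta \times_{T_\beta} Y_\beta$ where the values fail the cocycle condition is open. By Propositions~\ref{P:surjective}(a) and~\ref{P:single}(a), the value at a geometric point $(\eta_1,\eta_2)$ of $\varprojlim R_\beta$ is $\theta_{\eta_2}^{-1} \theta_{\eta_1}$. So this locus is empty in the limit, hence for some $\beta$. For this $\beta$ the cocycle condition holds, by Lemma~\ref{L:residue}. By the first paragraph, $\calF$ descends to a log model, and the result restricts to $\calE$ on $X$.

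(b) Take two objects on a log model, which we may call $T$, and a morphism between them on $X$. Choose $Y$ and $Z$ as before, and use only diagrams lying over the log scheme $T$. By Theorem~\ref{T:input}(b), the morphism extends uniquely to $Y$, and its two pullbacks to $Z$ agree. By Proposition~\ref{P:surjective}(b) and Lemma~\ref{L:residue}, its two pullbacks to some $R_\beta$ agree. By the first paragraph it descends to a log model. Likewise, a morphism which vanishes on $X$ vanishes on $Y$, hence on some log model.
\end{proof}

\begin{cor} \label{C:equivariant}
Suppose that a finite group $G$ acts on $(X,T)$ and on $\calE$, and that every $\rho_v$ is trivial. Then $\calE$ has an equivariant log-extension to an equivariant log model.
\end{cor}
\begin{proof}
Equivariant log models are cofinal, since one can take the closure of $X$ in the fibre product of the translates of a given one. By Theorem~\ref{T:extend}(b), the finitely many isomorphisms defining the action, and the relations among them, extend to one of these.
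\end{proof}

\section{Eliminating local monodromy} \label{sec:kill}

We return to the situation of the introduction. Blowing up $\overline{X} \setminus X$ gives a pair $(X,T)$, to which we pull back $\calE$. We will repeatedly replace $T$ by a further model, which we always take to be integrally closed in $X$.

\subsection{Construction of the stack}

\begin{defn}
A \emph{monodromy chart} consists of a variety $U$ \'etale over $T$, a finite group $G$, and an \'etale $G$-torsor $P^\circ \to U^\circ$, such that
\[
\ker(I_w \to G) = \ker(\rho_w) \qquad \mbox{for all $w \in \RZ(U^\circ,U)$.}
\]
We write $P$ for the integral closure of $U$ in $P^\circ$, so that $P/G = U$. Monodromy charts pull back to further models of $T$.
\end{defn}

\begin{lemma} \label{L:charts}
After replacing $T$ by a model, there are finitely many monodromy charts $(U_i,G_i,P_i^\circ)$ such that the $U_i$ cover $T$.
\end{lemma}
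\begin{proof}
By quasicompactness, it suffices to find a chart around each $v = (x,V) \in \RZ(X,T)$. Let $A$ be the strict henselization of $A_v$, and put $J = \gothm_{X,x} A$. Then $A/J$ is the strict henselization of $V$, and $J = tJ$ is also an ideal of $A[1/t]$. Whether a pair is henselian depends only on the ideal as a nonunital ring. Hence $A[1/t]$ is a henselian local ring with maximal ideal $J$, and its residue field has Galois group $I_v$.

The finite quotient $G = \rho_v(I_v)$ thus defines a $G$-torsor over $A[1/t]$. After replacing $T$, it comes from a torsor $P^\circ \to U^\circ$, for an \'etale neighborhood $U$ of the centre of $v$. There is a unique point $\eta \in \RZ(P^\circ,P)$ over the chosen lift of $v$ to $U$, and $\rho_\eta$ is trivial.

By Lemma~\ref{L:cofinal} and the finiteness of $P \to U$, we can make $\RZ(P^\circ,P)$ lie in any given neighborhood of $\eta$ by replacing $T$ and shrinking $U$. By Proposition~\ref{P:single}(c), we may therefore assume that local monodromy is trivial on all of $\RZ(P^\circ,P)$. By Corollary~\ref{C:equivariant}, there is an equivariant log-extension on some equivariant log model of $P$.

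By Remark~\ref{R:fixed}, the points of this log model at which the stabilizer acts unfaithfully on the fibre form a closed set. This set does not contain the centre of $\eta$, by the choice of $G$. Shrink once more, so that no point of $\RZ(P^\circ,P)$ is centred on it. By Remark~\ref{R:fixed}, we now have a monodromy chart.
\end{proof}

\begin{prop} \label{P:stack}
After replacing $T$ by a model, the stacks $[P_i/G_i]$ glue to a Deligne--Mumford stack $\calX_T$, proper over $T$, with $\calX_T \times_T U_i = [P_i/G_i]$. It has coarse space $T$ and contains $X$ as a dense open substack. The same holds for every further model of $T$.
\end{prop}
\begin{proof}
Put $U_{ij} = U_i \times_T U_j$, and let $P_{ij}$ be its integral closure in the $(G_i \times G_j)$-torsor $P_i^\circ \times_X P_j^\circ$. Suppose that $(1,g)$ fixes a geometric point of the limit of the $P_{ij}$ over all models of $T$. By Lemma~\ref{L:cofinal} and Proposition~\ref{P:temkin}, $(1,g)$ then lies in the image of $I_w$ for some $w \in \RZ(U_{ij}^\circ,U_{ij})$. The maps from $I_w$ to $G_i$ and to $G_j$ both have kernel $\ker(\rho_w)$, so $g=1$.

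By compactness and symmetry, we can replace $T$ so that $G_i$ and $G_j$ each act freely on $P_{ij}$, for all $i,j$. This remains true on further models. Since $P_{ij}/G_j = P_i \times_T U_j$, we obtain isomorphisms
\[
[P_i/G_i] \times_{U_i} U_{ij} \cong [P_{ij}/(G_i \times G_j)] \cong [P_j/G_j] \times_{U_j} U_{ij}.
\]
To glue, note that both projections $\coprod P_{ij} \rightrightarrows \coprod P_i$ are \'etale. The groupoid structure over $X$ extends uniquely to these schemes, because $P_{ij}$ is finite over $U_{ij}$ and $P_{ij} \times_{P_j} P_{jl}$ is integrally closed in its part over $X$. Let $\calX_T$ be the quotient of this groupoid. The stated properties can be checked over each $U_i$.
\end{proof}

Define log models of $\calX_T$ as for schemes, using representable proper morphisms to $\calX_T$ and log structures for the \'etale topology.

\begin{lemma} \label{L:stack cofinal}
Let $S$ be a variety \'etale over $\coprod P_i$. The pullbacks to $S$ of the log models of $\calX_T$ are cofinal among the log models of $(S^\circ,S)$. It suffices to use log models whose underlying stack is $\calX_{T'}$ for a model $T'$.
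\end{lemma}
\begin{proof}
By Lemma~\ref{L:cofinal}, the $\calX_{T'}$ are cofinal among the models of $\calX_T$, and their pullbacks $S_{T'}$ are cofinal among the models of $S$. We claim that at each $\eta \in \RZ(S^\circ,S)$, the pulled-back log structures have direct limit $A_\eta \cap A_\eta[1/t]^*$. Injectivity is proved by log blowups, as in Lemma~\ref{L:monoid}.

For surjectivity, take $b$ in this monoid. The field of $\eta$ is finite over that of its image $v \in \RZ(X,T)$. So some power $b^m$ is a unit times an element of $A_v$. On a neighborhood of the centre of $\eta$ in some $S_{T'}$, the divisor $m \operatorname{div}(b)$ is therefore pulled back from an open subset of $T'$. On a scheme which is integrally closed in its part over $X$, a Cartier divisor supported on the boundary has at most one $m$-th root so supported. Hence $\operatorname{div}(b)$ descends to an open substack of $\calX_{T'}$. On a further model, the ideal of its closure becomes invertible, and we add the resulting divisor to the log structure. This proves the claim.

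By the claim, the limit of the pulled-back system has a unique morphism to any given log model of $S$. Since fine log structures are finitely presented and the limit is quasicompact and quasiseparated, this morphism exists at a finite level. For the same reason, any two such morphisms agree at a further level.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The pullback of $\calE$ to $P = \coprod P_i$ has trivial local monodromy. By Theorem~\ref{T:extend}(a), it extends to a log model of $P$. By Theorem~\ref{T:extend}(b), its descent datum extends to a log model of $P \times_{\calX_T} P$, and the cocycle condition holds on a log model of the triple product. By Lemma~\ref{L:stack cofinal}, all of this happens on the pullbacks of a single log model with underlying stack $\calX_{T'}$. Thus $\calE$ has a log-extension to $\calX_{T'}$.

By Remark~\ref{R:fixed}, the locus in $P_{T'}$ where the stabilizer acts unfaithfully is closed. Its limit over further models is empty, by the definition of a monodromy chart. So it is empty for a suitable $T'$. Rename this model $T$ and put $\calX = \calX_T$. Then (a) and (b) hold.

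In (c), a lift of $g$ is a morphism of log schemes, so we can pull back the log-extension. Conversely, suppose that $g^* \calE$ has a log-extension. Put $Y_i = Y \times_T U_i$. By Lemma~\ref{L:rho}(a), the inertia group of each boundary divisor of $Y_i$ acts trivially on $\overline{\calE}$. The induced valuation of $(U_i^\circ,U_i)$ has height at most $1$, so it is either unbounded or centred on $U_i^\circ$. In both cases, the pullback of $P_i^\circ$ is unramified along that divisor. By Zariski--Nagata purity, it extends to a $G_i$-torsor over $Y_i$. This torsor is normal, so it maps equivariantly to $P_i$. We obtain lifts $Y_i \to [P_i/G_i]$. They glue, because $\calX$ is separated, $Y$ is normal, and the lift is unique over $X$.
\end{proof}

\subsection{Affine varieties}

\begin{lemma} \label{L:krasner}
Suppose that $X$ is affine, and let $v = (x,V) \in \RZ(X,T)$. For each open subgroup $H$ of $I_v$, there is an \'etale torsor over $X$ under a finite group $G$ such that $\ker(I_v \to G) \subseteq H$.
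\end{lemma}
\begin{proof}
We may assume that $V \neq k(x)$. Then the radical of $tV$ is the smallest nonzero prime of $V$. Localizing there gives an absolute value $|\cdot|$ on $k(x)$ which is centred outside $X$. As $X$ is affine, there is an $a \in \calO(X)$ with $|a(x)| > 1$. The chosen extension of $V$ extends $|\cdot|$ to $k(x)^{\alg}$, on which $I_v$ acts by isometries.

Choose $\theta$, separable over $k(x)$, whose stabilizer in $I_v$ lies in $H$. After scaling $\theta$, its minimal polynomial lifts to a monic polynomial $f \in \calO(X)[z]$. Fix $e > \deg(f)$, and put
\[
f_N(z) = z^{pe} + z + a^N f(z)^p.
\]
This polynomial is monic with derivative $1$. So the orderings of its roots form an \'etale torsor over $X$ under a symmetric group.

As $N \to \infty$, the polynomial $a^{-N} f_N(\theta + u)$ tends to $f(\theta+u)^p$. Its constant term tends to $0$, while its coefficient of $u^p$ tends to $f'(\theta)^p \neq 0$. By the Newton polygon, $f_N$ has a root $z_N$ with $|z_N - \theta| \to 0$. If $\gamma \in I_v$ fixes $z_N$, then $|\gamma \theta - \theta| \leq |z_N - \theta|$. For large $N$ this forces $\gamma \theta = \theta$, as in Krasner's lemma.
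\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:affine}]
For each $v \in \RZ(X,T)$, apply Lemma~\ref{L:krasner} with $H = \ker(\rho_v)$. Let $X_v$ be the resulting torsor, and let $T_v$ be the integral closure of $T$ in $X_v$. By Proposition~\ref{P:single}(c), the points of $\RZ(X_v,T_v)$ with nontrivial local monodromy form a closed set. Its image in $\RZ(X,T)$ is closed for the patch topology and does not contain $v$.

By compactness, finitely many of these images have empty intersection. Let $X'$ be the fibre product of the corresponding torsors. All local monodromy is trivial on $X'$, so Corollary~\ref{C:equivariant} gives (a) and (b).

In (c), the map $Y \setminus D \to T'$ extends over the generic points of $D$, by properness. The pullback of $\calE$ therefore has unipotent monodromy along each component of $D$. It has a log-extension by \cite[Proposition~4.4.4, Theorem~6.4.5]{part1}.
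\end{proof}

\begin{cor} \label{C:smooth}
Suppose that $X$ is smooth, and let $\overline{X}$ be any partial compactification.
\begin{enumerate}
\item[(a)] If $\dim(X) \leq 2$, then $\calE$ has a log-extension to a smooth Deligne--Mumford stack with normal crossings boundary, which is proper over $\overline{X}$ and isomorphic to it over $X$.
\item[(b)] If $X$ is affine and $\dim(X) \leq 3$, then there is a smooth pair, proper and surjective over $\overline{X}$ and finite \'etale over $X$, on which the pullback of $\calE$ has a log-extension.
\end{enumerate}
\end{cor}
\begin{proof}
For (a), resolve $\calX$ by repeatedly blowing up singular points and normalizing \cite{lipman}. Then blow up the points at which the boundary does not have normal crossings. Both procedures commute with \'etale maps and leave $X$ unchanged. Now pull back the log-extension. For (b), resolve $T'$ and its boundary without changing $X'$ \cite{cp1, cp2}, and apply Theorem~\ref{T:affine}(c).
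\end{proof}

\begin{remark}
The cover in Theorem~\ref{T:affine} cannot always be \'etale over the stack of Theorem~\ref{T:main}. For $p>2$, let $\calE$ be the first cohomology of the Legendre family on $\PP^1 \setminus \{0,1,\infty\}$. Then $\rho_v$ is trivial at $0$ and $1$, and has image of order $2$ at $\infty$. So $\calX$ is $\PP^1$ with a single point of order $2$, which has no nontrivial connected finite \'etale cover.
\end{remark}

\end{document}
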